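\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\kk}{\overline F}
\newcommand{\Mb}{\overline M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ex}{ex}

\title{Exceptional isogenies for Drinfeld modules of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

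\begin{abstract}
Let $\varphi$ be a Drinfeld $\bF_q[T]$-module of rank $r\ge3$ and generic characteristic over a global field, and let $D$ be any hypersurface in the moduli space. We show that $\varphi$ is isogenous to a point of $D$ modulo infinitely many primes. This solves the arithmetic just-likely intersection problem for a point and a divisor on these modular varieties, where no divisor is special. Over separable ground fields, we also show that almost all of the intersections are simple.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the isogenies that appear when a point of a modular variety is reduced modulo primes. The model result is due to Charles \cite{Ch}: two elliptic curves over a number field become geometrically isogenous modulo infinitely many primes. A point over a global field spreads out to a curve in the integral model, so its Hecke translates are expected to meet any given divisor. Charles' theorem says that, on the modular curve, these intersections are not confined to finitely many primes.

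The just-likely intersection conjecture \cite[Conjecture 1]{AHS}, together with the arithmetic analogue mentioned there, predicts the same behaviour for arbitrary subvarieties of complementary dimension in a Shimura variety. For instance, an abelian fourfold over a number field should be isogenous to a Jacobian modulo infinitely many primes. The arithmetic results in higher dimension that we know of concern \emph{special} divisors \cite{SSTT,Tay}. Their proofs express local intersection numbers through lattices of endomorphisms. An arbitrary divisor has no such description.

We solve the problem for a point and an arbitrary divisor on Drinfeld modular varieties of rank $r\ge3$. This setting is arithmetic in the same sense as the number field one: the moduli space is a family over a curve of primes, and heights grow along Hecke orbits. Proper special subvarieties have dimension at most $r/2-1$ (see \cite{Bre}), so none of them is a divisor.

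\subsection{Statement of results}
Let $F=\bF_q(\theta)$ and let $K/F$ be a finite extension. A Drinfeld module of rank $r$ is given by a twisted polynomial
\[
\varphi_T=\theta+g_1\tau+\dots+g_r\tau^r,\qquad g_r\neq0,
\]
where $\tau$ is the $q$-th power map. Give $g_i$ the weight $w_i=q^i-1$, and call a weighted homogeneous polynomial a \emph{form}. The coarse moduli space $M$ is the open subset $g_r\ne0$ of the weighted projective space $\Mb=\mathbb P(w_1,\dots,w_r)$. A subscript $v$ denotes reduction at a place $v$, which makes sense for almost all $v$.

\begin{theorem}\label{main}
Let $\varphi$ be a Drinfeld module of rank $r\ge3$ over $K$. Let $D\subset M_K$ be a nonempty hypersurface, and let $Z_0\subset M_K$ be closed of codimension at least two. There are infinitely many places $v$ of $K$ such that $\varphi_v$ is geometrically isogenous to a point of $D_v\setminus Z_{0,v}$. The kernel of the isogeny may be taken to be killed by a power of $T$.
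\end{theorem}

For example, let $J$ be a non-constant regular function on $M_K$ and let $c\in K$. Then $J$ takes the value $c$ on the isogeny class of $\varphi_v$ for infinitely many $v$.

Theorem \ref{main} follows from two asymptotic statements. The $\bF_q$-vector space $\varphi[T]$ contains $d=(q^r-1)/(q-1)$ lines. We call the quotients of $\varphi$ by these lines its \emph{neighbours}. Let $\cO_m=\cO_m(\varphi)$ be the multiset of endpoints of the $d^m$ paths of length $m$ starting at $\varphi$. The mean height $h_m$ of its members satisfies $h_m\asymp m$ (Proposition \ref{height}). For a closed subset $Z\subset\Mb$, let $h_Z$ be the height relative to $Z$. It is the logarithmic greatest common divisor of the equations of $Z$. Normalizations are in \S\ref{sub:heights}.

\begin{theorem}\label{gcd}
Let $r\ge3$, and let $Z\subset\Mb$ be closed of codimension at least two. Then
\[
d^{-m}\sum_{\psi\in\cO_m,\ \psi\notin Z}h_Z(\psi)=o(m).
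\]
\end{theorem}

\begin{theorem}\label{simple}
Let $r\ge3$ and suppose that $K/F$ is separable. Let $f$ be an absolutely irreducible form over $K$ of weight $k$, not proportional to $g_r$. Let $Z_0$ be as above, and let $S$ be any sufficiently large finite set of places. Then
\[
d^{-m}\sum_{v\notin S}\deg v\cdot\#\{\psi\in\cO_m:\ \ord_vf(\psi)=1,\ \psi_v\notin Z_{0,v}\}=k[K:F]\,h_m+o(m).
\]
\end{theorem}

Here each $v$ is extended to $K^{\rm sep}$ in any way. The main term is the full intersection number with $\{f=0\}$, divided by $d^m$. So multiple intersections and any finite set of places contribute negligibly.

\begin{remark}
The proof differentiates elements of $K$, and it gives nothing over number fields. We also do not treat two subvarieties of positive dimension, or coefficient rings other than $\bF_q[T]$.
\end{remark}

\subsection{Outline of proof}
As in \cite{CO} and \cite{Ch}, we compare a global intersection number with its local terms. The global number is easy to estimate. The difficulty is that a few members of $\cO_m$ could be so close to $D$ at one place that they account for all of it. We rule this out by a global argument in three steps.

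\subsubsection{Non-concentration}
The group $\GL_r(\bF_q((T)))$ permutes the subvarieties of the modular tower and of its first jet space. It preserves a measure given by their degrees. Property (T) then shows that the multiplicities in the $j$-th Hecke preimage of a subvariety are exponentially small compared with $d^j$.

\subsubsection{Codimension two}
The $j$-th preimage of a subvariety of codimension two has degree of order $d^j$, but it lies on a hypersurface of much smaller degree. We apply the product formula to that hypersurface at the points of $\cO_m$, and then let $m$ and $j$ grow, in that order. The boundary strata are Hecke stable and need a separate contraction inequality.

\subsubsection{Multiple intersections}
If $f(\psi)$ has a multiple zero, then its derivative vanishes as well. This is a condition of codimension two on jets. We show that the $j$-th preimage of $D$ satisfies an algebraic differential equation of small weight, and we apply the product formula once more.

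\subsection{Prior and related work}
Chai and Oort \cite{CO} introduced the local--global comparison for a product of modular curves over a finite field. It was developed for special divisors over number fields in \cite{Ch,SSTT,Tay}, and over function fields in \cite{MST,JS}. Non-special curves on Hilbert modular surfaces modulo a split prime are treated in \cite{AHS} by means of partial Frobenius maps, which are not available here. Zariski density of Hecke orbits on Drinfeld modular varieties is due to Breuer \cite{Bre} and Hubschmid \cite{Hub}. Lemma \ref{dense} is a version of it for jets.

Theorem \ref{gcd} is a modular counterpart of the bound of Bugeaud, Corvaja and Zannier \cite{BCZ}. The idea of deducing truncation at level one from a codimension two estimate on jet spaces comes from the work of Yamanoi \cite{Yam} and Noguchi--Winkelmann--Yamanoi \cite{NWY} on holomorphic curves in semi-abelian varieties. Voloch \cite{Vol} used derivations to bound local heights on abelian varieties in characteristic $p$. Spectral gaps are a standard tool for Hecke points \cite{COU}, and our inequality at the boundary is modelled on those of Eskin and Margulis \cite{EM}.

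\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up the Hecke correspondence and local heights. Section \ref{sec:global} estimates the global intersection and reduces Theorem \ref{simple} to Theorems \ref{gcd} and \ref{excess}. Sections \ref{sec:nc}, \ref{sec:gcd} and \ref{sec:mult} carry out the three steps above. Section \ref{sec:insep} treats inseparable fields and completes the proof of Theorem \ref{main}.

\section{Preliminaries on Drinfeld modular varieties}\label{sec:prelim}

\subsection{Basic setup}
Varieties are taken over $\kk$, and $p$ is the characteristic. Let $Y\subset\bA^r$ be the open subset $g_r\ne0$. Its points are Drinfeld modules. Two of them are isomorphic when they differ by a \emph{scaling} $g_i\mapsto c^{w_i}g_i$. We identify closed subsets of $\Mb$ with their cones in $\bA^r$, and we put
\[
\Delta_1=\{g_r=0\},\qquad \Delta_2=\{g_r=g_{r-1}=0\}.
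\]

Let $X_1$ be the affine space of pairs $u=1+a\tau$, $\hat u=\theta+b_1\tau+\dots+b_{r-1}\tau^{r-1}$. Give $a$ weight $w_1$ and $b_i$ weight $w_i$. Define $\pi_1,\pi_2:X_1\to\bA^r$ by
\[
\pi_1(u,\hat u)=\hat uu,\qquad \pi_2(u,\hat u)=u\hat u .
\]
Both maps are graded and send only the origin to the origin, so they are finite. The top coefficients of $\hat uu$ and $u\hat u$ are $b_{r-1}a^{q^{r-1}}$ and $ab_{r-1}^q$. Hence $\pi_1^{-1}Y=\pi_2^{-1}Y$. Over $Y$, the map $\pi_1$ classifies the lines $\ker u$ in the $T$-torsion, and $\pi_2$ classifies the hyperplanes $\ker\hat u$. So both are \'etale of degree $d$ there.

For $\varphi\in Y$ and a line $H=\bF_qx\subset\varphi[T]$, we have $a=a_H=-x^{1-q}$, and $u$ is an isogeny from $\varphi$ to the neighbour $\psi_H=u\hat u$. We always use this model of the neighbour. The product of the nonzero points of $H$ is $1/a_H$. Therefore
\begin{equation}\label{norm}
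\prod_Ha_H=\pm g_r(\varphi)/\theta,\qquad g_r(\psi_H)=a_H^{-w_r}g_r(\varphi)^q,\qquad \prod_Hg_r(\psi_H)=\pm\theta^{w_r}g_r(\varphi)^d .
\end{equation}
Let $X_j$ be the $j$-fold fibre product of $X_1$ that parametrizes paths of length $j$. Its two end maps are again written $\pi_1,\pi_2$. The Hecke operator is $(P\Phi)(\varphi)=d^{-1}\sum_H\Phi(\psi_H)$.

\subsection{Local heights}\label{sub:heights}
Logarithms are to base $q$. The absolute values of $F$ are normalized by $\log|x|_v=-\deg v\cdot\ord_vx$, and all absolute values on $\kk$ extend these. If a function $\Phi$ of the place is defined over a finite extension $L/F$, we write
\[
\int\Phi=[L:F]^{-1}\sum_w[L_w:F_w]\,\Phi(w).
\]
In an inequality between functions of a module and a place, $O(1)$ denotes a bounded function of the place alone that vanishes above almost all places of $F$. The letters $C,c$ denote positive constants.

Put $\|\psi\|=\max_i|g_i(\psi)|^{1/w_i}$ and $h(\psi)=\int\log\|\psi\|$. Since $\pi_1$ and $\pi_2$ are finite and graded,
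\begin{equation}\label{samenorm}
\log\|\psi_H\|=\log\|\varphi\|+O(1).
\end{equation}
For a form $f$ of weight $k$, put $\lambda_f(\psi)=\log(\|\psi\|^k/|f(\psi)|)$. Then $\lambda_f\ge-O(1)$, and $\int\lambda_f(\psi)=kh(\psi)$ when $f(\psi)\ne0$. We write $V=\lambda_{g_r}\ge0$.

For a closed subset $Z\subsetneq\Mb$, choose forms $f_i$ generating its radical ideal. Put $\lambda_Z=(\min_i\lambda_{f_i})^+$, where $x^+=\max(x,0)$, and $h_Z=\int\lambda_Z$. Any other set of equations for $Z$ gives a function bounded by $C\lambda_Z+O(1)$. See \cite{Sil} for this formalism.

Inequalities between local heights can be tested on arcs. An \emph{arc} is a point of $\bA^r(\kk[[t]])$ with $g_r\ne0$ and with nonzero reduction modulo $t$. That reduction is its \emph{centre}. We evaluate local heights on arcs with the $t$-adic absolute value. The neighbours of an arc are again arcs, after a finite extension of $\kk((t))$.

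\begin{lemma}\label{arcs}
Fix $j$ and a closed subset $Z'\subsetneq\Mb$. Let $\Phi(\chi)$ be formed from finitely many functions $\lambda_f(\chi)$ and $\lambda_f(\psi)$, $\psi\in\cO_j(\chi)$, by rational linear combinations, maxima and minima, symmetrically in the $\psi$. Suppose that $\Phi\ge0$ on every arc centred outside $Z'$ on which these functions are finite. Then $\Phi+C\lambda_{Z'}\ge-O(1)$ outside a proper closed subset of $\Mb$.
\end{lemma}

\begin{proof}
Choose a normal projective variety, generically finite over $\Mb$, on which the $d^j$ endpoints are morphisms to $\Mb$. Each $\lambda_f$ is then a Weil function of a $\mathbb Q$-Cartier divisor. After further normalized blow-ups, the same holds for all the maxima and minima that occur, and for $\lambda_{Z'}$. So $\Phi$ is a Weil function of a $\mathbb Q$-Cartier divisor. Testing on arcs through general points of its components shows that its negative part lies over $Z'$. Adding a large multiple of the divisor of $\lambda_{Z'}$ makes it effective.
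\end{proof}

\subsection{Degrees}
For a finitely generated positively graded domain $B$ over $\kk$ of dimension $s$, put
\[
\deg B=\lim_{N\to\infty}s!\,N^{-s}\dim B_{\le N}.
\]
A finite graded extension of domains multiplies this number by the degree of the field extension. We thus have the degree of an irreducible cone, and we extend it additively to equidimensional cones. A cone in $\bA^r$ of dimension $s$ has $s$ algebraically independent coordinates, so its degree is at least $w_r^{-r}$.

\begin{lemma}\label{mindeg}
Let $\cV$ be a finite-dimensional $\kk$-subspace of a field, with $1\in\cV$. Suppose that $\cV$ generates a subfield of transcendence degree $s$. Let $\cV^N$ be the span of the $N$-fold products. Then $\dim\cV\le s+\lim_N s!\,N^{-s}\dim\cV^N$.
\end{lemma}

\begin{proof}
The ring $\bigoplus_N\cV^N$ defines a non-degenerate variety of dimension $s$ in a projective space of dimension $\dim\cV-1$. The limit is its degree, which exceeds its codimension.
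\end{proof}

\section{Arithmetic intersection theory}\label{sec:global}

\subsection{Global intersection}
Fix $\varphi$ over $K$, and put $h_m=d^{-m}\sum_{\psi\in\cO_m}h(\psi)$. Note that $d>r$.

\begin{proposition}\label{height}
Every $\psi\in\cO_m$ satisfies $h(\psi)\le m+C$. Moreover $h_m\ge(\frac1r-\frac1d)m-C$.
\end{proposition}

\begin{proof}
By \cite[Theorem 3.1]{BPR}, an isogeny whose kernel is killed by $N\in\bF_q[T]$ changes $h$ by at most $\deg N+q/(q-1)$. This gives the first claim.

Fix a place above $\infty$, and so an embedding $\kk\subset\bC_\infty$. Our isogenies have constant term $1$. Hence the period lattice of $\psi\in\cO_m$ contains that of $\varphi$ with index $q^m$. The covolume of a lattice is the product of its successive minima, so a shortest nonzero period $\xi$ of $\psi$ satisfies $\log|\xi|\le-m/r+C$.

The exponential of $\xi/\theta$ is a root $x$ of $\psi_T$ with $|x|=|\xi/\theta|$. The equation $\psi_T(x)=0$ forces $\|\psi\||x|\ge1$. Thus $\log\|\psi\|\ge m/r-C$. By \eqref{norm}, the mean of $\log|g_r(\psi)|$ over $\cO_m$ is $\log|g_r(\varphi)|+mw_r/d$. So the mean of $V$ at this place is at least $w_r(\frac1r-\frac1d)m-C$. Finally, $V\ge0$ at every place and $\int V=w_rh$.
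\end{proof}

For a function $\Phi$ of a module and a place, we write
\[
\av{\Phi}_m=d^{-m}\sum_{\psi\in\cO_m}\int\Phi(\psi),
\]
omitting those $\psi$ at which $\Phi$ is infinite. For $\Phi=\lambda_f$ or $\lambda_Z$, each remaining integral is $O(m)$. Proposition \ref{nc}(c) below shows that the proportion of $\cO_m$ in a fixed proper closed subset tends to zero. So discarding these points, or all paths through them, changes such an average by $o(m)$. We will do this without comment. In particular,
\begin{equation}\label{global}
\av{\lambda_f}_m=kh_m+o(m)
\end{equation}
for every nonzero form $f$ of weight $k$.

\subsection{Reduction to two estimates}
For a place $v$ of $K$, let $\ell_v=-\log|\varpi_v|$, where $\varpi_v$ is a uniformizer. Thus $[K_v:F_v]\ell_v=\deg v$. The \emph{excess} of a form $f$ is $\ex_f=(\lambda_f-\ell_v)^+$.

\begin{theorem}\label{excess}
In the setting of Theorem \ref{simple}, we have $\av{\ex_f}_m=o(m)$.
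\end{theorem}

\begin{proof}[Proof of Theorem \ref{simple} assuming Theorems \ref{gcd} and \ref{excess}]
Take $S$ so large that, outside $S$, the elements $\theta$ and $g_r(\varphi)$ are units, and the coefficients of $\varphi$, of $f$ and of the equations of $Z_0$ are integral. For $v\notin S$, every $\psi\in\cO_m$ is defined over an unramified extension, is integral, and has $g_r(\psi)$ a unit. So $\lambda_f(\psi)=\ell_v\ord_vf(\psi)$.

We split the left side of \eqref{global} into four parts.
\begin{itemize}
\item At places in $S$ we have $|\lambda_f|\le\ex_f+O(1)$.
\item If $v\notin S$ and $\ord_vf(\psi)\ge2$, then $\lambda_f\le2\ex_f$.
\item If $v\notin S$, $\ord_vf(\psi)=1$ and $\psi_v\in Z_{0,v}$, then $\lambda_f\le C\lambda_{\overline{Z}_0}+O(1)$.
\end{itemize}
These three parts are $o(m)$. The remaining part is the left side of Theorem \ref{simple} divided by $[K:F]$.
\end{proof}

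A single place contributes at most $\deg v$ to the sum in Theorem \ref{simple}, while $h_m\to\infty$. So infinitely many places contribute as $m$ varies. At each of them the isogeny $\varphi\to\psi$ reduces to an isogeny. This proves Theorem \ref{main} for $D=\{f=0\}$ whenever the conclusion of Theorem \ref{excess} holds.

\section{Non-concentration of Hecke orbits}\label{sec:nc}

In this section we allow any $r\ge2$, since the boundary involves rank $r-1$.

\subsection{Jets}
Let $\partial=d/d\theta$, extended to $F^{\rm sep}$. Let $\cJ=Y\times\bA^r$, with coordinates $(g,g')$, and give $g_i'$ weight $w_i$. We view a point of $\cJ$ as the Drinfeld module
\[
(\theta+\epsilon)+\sum_i(g_i+\epsilon g_i')\tau^i
\]
over the dual numbers. Lines in the $T$-torsion lift uniquely, so each point of $\cJ$ has $d$ neighbours. Passing to a given neighbour is an affine isomorphism between fibres of $\cJ\to Y$. The \emph{jet} of $\chi\in Y(F^{\rm sep})$ is $(\chi,\partial\chi)$. Its neighbours are the jets of the neighbours of $\chi$.

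Put $G=\GL_r(\bF_q((T)))$ and $\cK=\GL_r(\bF_q[[T]])$. Let $G^0\subset G$ be the subgroup of elements with unit determinant. Let $Y_\infty\to Y$ be the $\cK$-torsor of bases of the $T$-adic Tate module, and let $\cJ_\infty$ be its pullback to $\cJ$. The group $G$ acts on both through $T$-power quasi-isogenies with constant term $1$. This action commutes with scaling.

\begin{lemma}\label{dense}
A nonempty closed subset $Z\subset\cJ$ whose preimage in $\cJ_\infty$ is $G^0$-stable is all of $\cJ$.
\end{lemma}

\begin{proof}
Let $\Omega\subset\bC_\infty^r$ be the set of vectors with $F_\infty$-linearly independent coordinates. Drinfeld's uniformization \cite{Dr} is a surjective local analytic isomorphism $\Psi_0:\Omega\to Y(\bC_\infty)$.

Let $a\in\bF_q[T^{\pm1}]$ act on $\bC_\infty[\epsilon]$ by $a(\theta)+\epsilon a'(\theta)$. For $z=z_0+\epsilon z_1$ with $z_0\in\Omega$, let $\Lambda_z$ be the $\bF_q[T]$-span of the coordinates of $z$. The product $X\prod_{0\ne\xi\in\Lambda_z}(1-X/\xi)$ converges locally uniformly in $z$, because $|a'(\theta)|\le|a(\theta)|$. The usual product formulas attach a point $\Psi(z)\in\cJ(\bC_\infty)$ to $\Lambda_z$, and an isogeny with constant term $1$ to each inclusion of such lattices.

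The map $\Psi$ is analytic and lifts $\Psi_0$. It is affine in $z_1$ with linear part $d\Psi_0$. So it too is a surjective local isomorphism. By hypothesis, $\Psi^{-1}Z$ is stable under $\SL_r(\bF_q[T^{\pm1}])$.

Take $z\in\Psi^{-1}Z$, indices $i\ne j$, and an equation $\Theta$ of $Z$. Let $E_{ij}$ be the matrix unit. The function
\[
(x,y)\longmapsto\Theta\big(\Psi((1+(x+\epsilon y)E_{ij})z)\big)
\]
is analytic on a small bidisc, whose radius is locally uniform in $z$. Since $\bF_q[\theta^{\pm1}]$ is dense in $F_\infty$, it vanishes at $(a,\partial a)$ for all small $a\in F_\infty$. These points include $(s^p+\theta t^p,t^p)$ for all small $s,t\in F_\infty$. So the function is identically zero.

We can therefore move any one coordinate of $z$ by an arbitrary small element of $\bC_\infty[\epsilon]$ without leaving $\Psi^{-1}Z$. Moving the coordinates in turn shows that $\Psi^{-1}Z$ contains a neighbourhood of $z$. Hence $Z=\cJ$.
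\end{proof}

\subsection{The spectral gap}
Let $\cX$ be the set of proper irreducible closed subsets of $\cJ$ that are stable under scaling. For $Z\in\cX$, let $\mu(Z)$ be the product of two numbers: the degree of the closure of its image in $\bA^r$, and the degree of its generic fibre over that image. Thus $\mu(Z)\ge w_r^{-r}$. We identify a cone in $Y$ with its preimage in $\cJ$, and then $\mu=\deg$.

Let $p_j(Z',Z)$ be the proportion of paths of length $j$ from a geometric generic point of $Z'$ that end at a generic point of $Z$.

\begin{proposition}\label{nc}
Let $Z\in\cX$.
\begin{enumerate}
\item[(a)] $\sum_{Z'}\mu(Z')p_j(Z',Z)=\mu(Z)$.
\item[(b)] $\sup_{Z'}p_j(Z',Z)\to0$. If $r\ge3$, this supremum is at most $C\rho^j$ with $\rho<1$.
\item[(c)] $P^j\mathbf 1_Z\to0$ uniformly on $\cJ(\kk)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cX_\infty$ be the set of points of $\cJ_\infty$ above the generic points of the members of $\cX$. The group $G$ acts on it, and $\cK\backslash\cX_\infty=\cX$. We first construct an invariant measure.

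For an open subgroup $U\subset\cK$, let $R_U$ be the integral closure of $\kk[g_1,\dots,g_r]$ in the coordinate ring of $U\backslash Y_\infty$. It is a finite graded algebra. For $x\in\cX_\infty$, define $\mu_U(x)$ in the same way as $\mu$, using $R_U$ and the image of $x$ in $U\backslash\cJ_\infty$. Give the orbit $Ux$ the mass $\mu_U(x)/[\cK:U]$. The transition maps are finite \'etale and degrees are multiplicative, so these masses are additive. They define a measure lifting $\mu$.

The group $G$ is generated by $\cK$ and $\gamma=\operatorname{diag}(T^{-1},1,\dots,1)$. Since $\pi_1$ and $\pi_2$ are finite, $G$ preserves the graded ring $\bigcup_UR_U$. It also acts by affine maps on the fibres of $\cJ_\infty$, and it is unimodular. So the measure is $G$-invariant. This gives (a), and a unitary representation of $G$ on $L^2(\cX_\infty)$.

This representation has no nonzero $G^0$-invariant vector. Indeed, such a vector is a square-summable function on $\cX$. A nonzero level set of it is finite, because $\mu$ is bounded below. The union of its members would contradict Lemma \ref{dense}.

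On $\cK$-invariant vectors, $P$ is composition with $\gamma$ followed by orthogonal projection to the $\cK$-invariants. So $\|P\xi\|=\|\xi\|$ only if $\xi$ is invariant under $\cK$ and $\gamma\cK\gamma^{-1}$. These two groups generate $G^0$, so $P^*P$ has no nonzero fixed vector. The spherical Hecke algebra is commutative, so $P$ is normal. Hence $\|P^j\xi\|^2=\av{(P^*P)^j\xi,\xi}\to0$.

If $r\ge3$, then $G^0$ has property (T), since it contains $\SL_r(\bF_q((T)))$ as a cocompact normal subgroup \cite[Theorems 1.4.15 and 1.7.1]{BHV}. Unit vectors with $\|P\xi\|\to1$ would be almost invariant under the compact generating set $\cK\cup\gamma\cK\gamma^{-1}$. So $\|P\|<1$. Now (b) follows from
\[
\mu(Z')p_j(Z',Z)^2\le\|P^j\mathbf 1_{\{Z\}}\|^2 .
\]

We prove (c) by induction on $\dim Z$. Given $\varepsilon>0$, choose $j$ such that $p_j(Z',Z)\le\varepsilon$ for all $Z'$. The set $Z''=\{P^j\mathbf 1_Z>\varepsilon\}$ is closed and stable under scaling, and it has smaller dimension than $Z$. Since $P^{i+j}\mathbf 1_Z\le\varepsilon+P^i\mathbf 1_{Z''}$, the claim follows.
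\end{proof}

\subsection{Pulling back local heights}
From now on $r\ge3$. Let $Z\subsetneq\Mb$ be irreducible and not contained in $\Delta_1$, and fix $j$. Let $Z_1,Z_2,\dots$ be the finitely many cones for which $\nu_i:=d^jp_j(Z_i,Z)$ is positive. They have the same dimension as $Z$. For $1\le n\le d^j$, put
\[
Z^{(n)}=\bigcup_{\nu_i\ge n}Z_i .
\]
By Proposition \ref{nc}, with $C$ independent of $j$,
\begin{equation}\label{levels}
\sum_n\deg Z^{(n)}=d^j\deg Z,\qquad Z^{(n)}=\emptyset\ \text{ for }n>C\rho^jd^j .
\end{equation}

\begin{lemma}\label{pullback}
Let $f_n$ be a nonzero form vanishing on $Z^{(n)}$, with $f_n=1$ if $Z^{(n)}$ is empty. There is a closed set $Z'$ with $\dim Z'<\dim Z$ such that, for $\chi$ outside a proper closed subset, the $n$-th largest of the numbers $\lambda_Z(\psi)$, $\psi\in\cO_j(\chi)$, is at most
\[
\lambda_{f_n}(\chi)+C_j\lambda_{Z'}(\chi)+O(1).
\]
\end{lemma}

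\begin{proof}
Let $Z'$ be the union of $\pi_1\pi_2^{-1}(Z\cap\Delta_1)$, the pairwise intersections of the $Z_i$, and the closures of the loci in $Z_i\cap Y$ from which more than $\nu_i$ paths end in $Z$. By Lemma \ref{arcs}, it suffices to prove the bound $\lambda_{f_n}(\chi)$ for an arc $\chi$ centred outside $Z'$.

If the centre lies on no $Z_i$, then every $\lambda_Z(\psi)$ is zero. Otherwise it lies in $Y$ and on a unique $Z_i$, and at most $\nu_i$ of the $\lambda_Z(\psi)$ are nonzero. Near the centre of each corresponding path in $X_j$, the scheme $\pi_2^{-1}Z$ is reduced, because $\pi_2$ is \'etale, and $\pi_1$ maps it into $Z_i$. For $n\le\nu_i$, the function $\pi_1^*f_n$ therefore lies in its ideal. So $\lambda_Z(\psi)\le\lambda_{f_n}(\chi)$.
\end{proof}

\section{Subvarieties of codimension two}\label{sec:gcd}

Theorem \ref{gcd} says that $\av{\lambda_Z}_m=o(m)$. We prove it first for $\Delta_2$, then for subsets of $\Delta_1$, and then in general.

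\subsection{The deep boundary}

\begin{proposition}\label{deep}
We have $\av{\lambda_{\Delta_2}}_m=O(\sqrt m)$.
\end{proposition}

\begin{proof}
Fix a module $\chi$ and a place. For $0\ne x\in\chi[T]$, put $s(x)=\log(\|\chi\||x|)$. The Newton polygon of $\chi_T$ gives
\[
\min_xs(x)=O(1),\qquad \sum_xs(x)=V+O(1).
\]
Let $U(\chi)$ be the positive part of $\min_W\sum_{0\ne x\in W}s(x)$, where $W$ runs over the hyperplanes of $\chi[T]$. Then $U\le V+O(1)$. The minimum is attained by any $W$ that contains all points of non-maximal absolute value. We fix such a $W$.

Let $x$ be a largest point of $W$. The polynomial $\chi_T$ has at least $q^{r-1}$ roots of absolute value at most $|x|$. So $|g_i||x|^{w_i}\ge|\theta|$ for $i=r-1$ or $i=r$. This gives
\begin{equation}\label{U}
\lambda_{\Delta_2}\le w_rU+O(1).
\end{equation}

\emph{The neighbours of $\chi$ and the function $V$.} For $H=\bF_qx$, put $\alpha_H=(q-1)s(x)$. Then $\sum_H\alpha_H=V+O(1)$. By \eqref{norm} and \eqref{samenorm},
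\[
V(\psi_H)=qV-w_r\alpha_H+O(1),\qquad\text{so}\qquad PV=V+O(1).
\]
The smallest $\alpha_H$ is $O(1)$, and every $H\not\subset W$ attains the largest. For such $H$ we get $\alpha_H\ge V/(d-1)-O(1)$. Hence
\begin{equation}\label{drop}
V(\psi_H)\le\Big(1-\frac{q-1}{d-1}\Big)V+O(1)\qquad(H\not\subset W).
\end{equation}

\emph{The neighbours of $\chi$ and the function $U$.} If $H\not\subset W$, then $u(W)$ is a hyperplane in $\psi_H[T]$, and $|u(x)|\le|x|$ on $W$. So $U(\psi_H)\le U+O(1)$.

Now let $H=\bF_qx\subset W$. For a finite subspace $W'$, let $\Pi(W')$ be the product of the absolute values of its nonzero points. Let $e_{W'}$ be the twisted polynomial with kernel $W'$ and constant term $1$. Its top coefficient has absolute value $1/\Pi(W')$. From $e_W=e_{u(W)}u$ we get
\[
\Pi(u(W))=\Pi(W)|a_H|^{q^{r-2}}.
\]
Write $\chi_T=(\theta+\beta\tau)e_W$. The equation $\theta\eta+\beta\eta^q=x$ has a root with $|\eta|\le|x/\theta|$, since the reciprocals of its roots sum to $\theta/x$. Choose $y$ with $e_W(y)=\eta$. Then $\chi_T(y)=x$, so $W_H=u(W)+\bF_qu(y)$ is a hyperplane in $\psi_H[T]$. Each nonzero coset of $u(W)$ in $W_H$ contributes $\Pi(u(W))|\eta|$ to $\Pi(W_H)$. Thus
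\[
\Pi(W_H)=\Pi(u(W))^q|\eta|^{q-1}\le|\theta|^{1-q}\,\Pi(W)^q\,|a_H|^{q^{r-1}-1}.
\]
There are $(q^{r-1}-1)/(q-1)$ lines in $W$, and $\prod_{H\subset W}|a_H|=1/\Pi(W)$. So the mean of $U(\psi_H)$ over $H\subset W$ is also at most $U+O(1)$.

\emph{Contraction.} Let $\sigma=q^{r-1}/d$. Let $V_1$ and $V_2$ be the means of $V(\psi_H)$ over $H\not\subset W$ and over $H\subset W$. Cauchy--Schwarz on each of the two groups gives
\[
P\sqrt{UV}\le\sqrt{U+O(1)}\,\big(\sigma\sqrt{V_1}+(1-\sigma)\sqrt{V_2}\big).
\]
We have $\sigma V_1+(1-\sigma)V_2=V+O(1)$. By \eqref{drop} and the strict concavity of the square root, the last factor is at most $\rho_0\sqrt{V+O(1)}$, where $\rho_0<1$ depends only on $q$ and $r$. Hence
\[
P\sqrt{UV}\le\rho_0\sqrt{UV}+O(1)\cdot(1+\sqrt V).
\]
The error term is supported above finitely many places, and $\av V_m=O(m)$. So
\[
\av{\sqrt{UV}}_{m+1}\le\rho_0\av{\sqrt{UV}}_m+O(\sqrt m).
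\]
It follows that $\av{\sqrt{UV}}_m=O(\sqrt m)$. Since $U\le\sqrt{UV}+O(1)$, we conclude by \eqref{U}.
\end{proof}

\subsection{The boundary divisor}

\begin{proposition}\label{boundary}
If $Z\subsetneq\Delta_1$ is closed, then $\av{\lambda_Z}_m=o(m)$.
\end{proposition}

\begin{proof}
The stratum $\Delta_1\setminus\Delta_2$ is the moduli space in rank $r-1$. Let $P'$ be its Hecke operator, and put $Q=\frac1d\,\mathrm{Id}+\frac{d-1}dP'$. Let $\varepsilon>0$ be rational. The operator $Q^j$ is a binomial average of powers of $P'$. By Proposition \ref{nc}(c) in rank $r-1$, we may fix $j$ with $Q^j\mathbf 1_Z\le\varepsilon$ on this stratum.

Let $\chi$ be an arc with centre $\bar\chi\in\Delta_1\setminus\Delta_2$. Its integral $T$-torsion points reduce bijectively to $\bar\chi[T]$, and they span $(d-1)/q$ lines. For these lines $a_H$ is a unit and $V(\psi_H)=qV(\chi)$. The centres of the $\psi_H$ are the neighbours of $\bar\chi$. For the other $q^{r-1}$ lines, $a_H$ reduces to zero and $b_{r-1}$ is a unit. Then $\psi_H$ has centre $\bar\chi$, and $V(\psi_H)=q^{1-r}V(\chi)$.

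So when paths are weighted by $V$, their centres move according to $Q$. On arcs we have $\lambda_Z\le V$, and $\lambda_Z=0$ unless the centre lies in $Z$. Therefore
\[
P^j\lambda_Z(\chi)\le V(\chi)\,Q^j\mathbf 1_Z(\bar\chi)\le\varepsilon V(\chi).
\]
For arcs centred in $Y$, the left side is zero. Lemma \ref{arcs} now gives $P^j\lambda_Z\le\varepsilon V+C\lambda_{\Delta_2}+O(1)$. By Proposition \ref{deep}, $\av{\lambda_Z}_{m+j}\le\varepsilon w_rm+o(m)$.
\end{proof}

\subsection{The interior}

\begin{proof}[Proof of Theorem \ref{gcd}]
We use induction on $\dim Z$. We may assume that $Z$ is irreducible and, by Proposition \ref{boundary}, that $Z\not\subset\Delta_1$. Fix $j$, and put $\delta_n=\deg Z^{(n)}$.

The polynomials of weight at most $k$ form a space of dimension at least $ck^r$. For $k\ge w_r$, Lemma \ref{mindeg} shows that their restrictions to the cone $Z_i$ span a space of dimension at most $Ck^{r-2}\deg Z_i$. So some nonzero polynomial of weight at most $C\sqrt{\delta_n}$ vanishes on $Z^{(n)}$. Let $f_n$ be a nonzero homogeneous component of it. Here $C$ is independent of $j$.

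Sum Lemma \ref{pullback} over $n$ and average over $\chi\in\cO_m$. The term involving $Z'$ is $o(m)$ by induction. By \eqref{global}, \eqref{levels} and Cauchy--Schwarz,
\[
\limsup_{m\to\infty}\frac{\av{\lambda_Z}_{m+j}}m\le Cd^{-j}\sum_n\sqrt{\delta_n}\le C\rho^{j/2}.
\]
Now let $j\to\infty$.
\end{proof}

\section{Multiple intersections}\label{sec:mult}

We now prove Theorem \ref{excess}. Let $D=\{f=0\}$ and fix $j\ge1$. Form the divisors $D_i$ and $D^{(n)}$ as before Lemma \ref{pullback}.

Over $Y$, the scheme $\pi_2^{-1}D$ is geometrically reduced over $K$. So its geometric components, and their images $D_i$, are defined over $K^{\rm sep}$. Each $D^{(n)}$ is Galois stable. It therefore has an equation $f_n$ over $K$ that is squarefree over $\kk$.

Fix $n$ with $D^{(n)}$ nonempty. Let $f_n^\partial$ be obtained by applying $\partial$ to the coefficients of $f_n$, and put
\[
f_{n,s}=\frac{\partial f_n}{\partial g_s},\qquad f_n'=f_n^\partial+\sum_sf_{n,s}\,g_s' .
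\]
The value of $f_n'$ at the jet of $\chi$ is $\partial(f_n(\chi))$. For a component $D_i$ of $D^{(n)}$, let $J(D_i)$ be the closure of the locus $f_n'=0$ over the generic point of $D_i$. It is the variety of jets tangent to $D_i$, and it has dimension $2r-2$.

\subsection{An auxiliary differential equation}

\begin{lemma}\label{aux}
For every $e\ge1$ there is a nonzero weighted homogeneous polynomial $\Theta(g,g')$ that vanishes on $J(D_i)$ for all components $D_i$ of $D^{(n)}$, has degree at most $e$ in $g'$, and has weight at most
\[
C\big(e^{-1}\deg D^{(n)}+je\big).
\]
The constant $C$ is independent of $j$, $n$ and $e$.
\end{lemma}

\begin{proof}
Let $k\ge2w_rje$. The polynomials of weight at most $k$ and of degree at most $e$ in $g'$ form a space of dimension at least $ck^re^r$. Let $\cV$ be the image of this space in the function field of $J(D_i)$. We claim that
\begin{equation}\label{count}
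\dim\cV\le Ck^{r-1}e^{r-1}\deg D_i .
\end{equation}
Given the claim, a nonzero polynomial vanishes on all the $J(D_i)$ as soon as $ke>C\deg D^{(n)}$. These varieties are stable under scaling, so we may take a homogeneous component.

To prove the claim, choose a component $E$ of $\pi_2^{-1}D\subset X_j$ lying over $D_i$. Let $B$ be its graded coordinate ring, and let $\kappa$ be its degree over $D_i$. Thus $\deg B=\kappa\deg D_i$. Write $\chi$ and $\psi$ for the two ends of the generic path in $E$. Both maps $E\to D_i$ and $E\to D$ are generically \'etale. So jets tangent to $D_i$ at $\chi$ correspond to jets tangent to $D$ at $\psi$.

The latter are parametrized by $r-1$ of the coordinates $g_s'(\psi)$, say $y_1,\dots,y_{r-1}$. The remaining coordinate is affine in $y$, with a partial derivative of $f$ as denominator. Along one step of the path, the jet at the start is an affine function of the jet at the end. By Cramer's rule its coefficients are fixed polynomials on $X_1$ divided by the Jacobian of $\pi_2$. Composing $j$ steps, we find $0\ne\beta\in B$ such that $\beta$ and all $\beta g_s'(\chi)$ are polynomials of degree at most one in $y$, with coefficients in $B_{\le Cj}$.

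Hence $\beta^{eN}\cV^N$ consists of polynomials of degree at most $eN$ in $y$, with coefficients in $B_{\le CkN}$. Choose $\kappa$ elements of $B$ that form a basis of $\kk(E)$ over $\kk(D_i)$. They remain linearly independent over $\kk(J(D_i))$, which is purely transcendental over $\kk(D_i)$. Multiplying by them gives
\[
\kappa\dim\cV^N\le(eN+1)^{r-1}\dim B_{\le CkN+N_0},
\]
with $N_0$ independent of $N$. So $\lim_NN^{2-2r}\dim\cV^N\le Ck^{r-1}e^{r-1}\deg D_i$. Lemma \ref{mindeg} now gives \eqref{count}.
\end{proof}

\subsection{The size of derivatives}
Every member of $\cO_m$ is defined over $L=K(\varphi[T^m])$. For a place $w$ of $L$ above $v$, with uniformizer $t_w$, put $\cN_w=\max(1,|\partial t_w|)$. Expanding $y\in L$ in powers of $t_w$ gives
\begin{equation}\label{deriv}
\log|\partial y|\le\log|y|+\log\cN_w+\ell_v,\qquad\text{and}\qquad |\partial y|\le\cN_w\ \text{ if }|y|\le1 .
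\end{equation}
Use the first bound above $S$ and the second elsewhere, where $\|\chi\|=1$. For $\chi\in\cO_m$ we obtain
\begin{equation}\label{derivg}
\log|\partial g_s(\chi)|\le w_s\log\|\chi\|+\log\cN+O(1).
\end{equation}

\begin{lemma}\label{different}
We have $\int\log\cN\le Cm$ for $m\ge1$, where $C$ depends only on $\varphi$, $K$ and $\partial$.
\end{lemma}

\begin{proof}
Fix $v$. The $T$-power torsion of $\varphi$ is bounded at $v$, since large points escape to infinity under $\varphi_T$. Choose $\beta\in K$ with $|\beta|$ at least this bound, and take $\beta=1$ for $v\notin S$.

The field $L$ is built from $K$ in at most $rm$ steps. Each step adjoins a root of a polynomial $(\varphi_T(\beta X)-x)/(g_r\beta^{q^r})$, where $x$ is a torsion point already adjoined. This polynomial is monic and integral at $v$, and its derivative is the constant $\theta\beta^{1-q^r}/g_r$. So the different $\mathfrak d$ of $L_w/K_v$ satisfies $-\log|\mathfrak d|\le C_vm$, with $C_v=0$ for $v\notin S$. Finally, $|\partial t_w|=|\partial\varpi_v|/|\mathfrak d|$.
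\end{proof}

\subsection{The product formula}

\begin{proposition}\label{onelevel}
With $C$ independent of $j$, $n$ and $e$, we have
\[
\limsup_{m\to\infty}\frac{\av{\ex_{f_n}}_m}m\le C\big(e^{-1}\deg D^{(n)}+je\big).
\]
\end{proposition}

\begin{proof}
Let $\Theta$ be as in Lemma \ref{aux}, and let $k$ be its weight. For each $s$ with $f_{n,s}\ne0$, divide $f_{n,s}^e\Theta$ by $f_n'$ as a polynomial in $g_s'$. The remainder does not involve $g_s'$. It therefore vanishes identically over every $D_i\subset D^{(n)}$ on which $f_{n,s}$ is not zero. So its product with $f_{n,s}$ is divisible by $f_n$. We obtain homogeneous identities
\begin{equation}\label{ideal}
f_{n,s}^{\,e+1}\Theta=A_sf_n+B_sf_n',
\end{equation}
where $A_s$ and $B_s$ have degrees at most $e$ and $e-1$ in $g'$.

Evaluate at the jet of $\chi\in\cO_m$, and put
\[
\Gamma=k\log\|\chi\|+e\log\cN-\log|\Theta(\chi,\partial\chi)| .
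\]
By \eqref{derivg} we have $\Gamma\ge-O(1)$. Now apply \eqref{deriv} to $y=f_n(\chi)$. Together with \eqref{derivg} and \eqref{ideal}, it gives
\[
\Gamma\ge\lambda_{f_n}(\chi)-\ell_v-(e+1)\lambda_{f_{n,s}}(\chi)-O(1)
\]
for every such $s$. Let $\Sigma$ be the common zero locus of $f_n$ and all the $f_{n,s}$. It has codimension at least two, since $f_n$ is squarefree. The lower bounds for $\Gamma$ combine to
\[
\ex_{f_n}(\chi)\le\Gamma+C'\lambda_\Sigma(\chi)+O(1),
\]
where $C'$ may depend on $j$, $n$ and $e$.

If $\Theta(\chi,\partial\chi)\ne0$, then the product formula, Proposition \ref{height} and Lemma \ref{different} give
\[
\int\Gamma=kh(\chi)+e\int\log\cN\le C(k+e)m .
\]
By Proposition \ref{nc}(c), the proportion of $\chi\in\cO_m$ whose jet lies on $\{\Theta=0\}$ tends to zero. These points contribute $o(m)$ to $\av{\ex_{f_n}}_m$. Finally, $\av{\lambda_\Sigma}_m=o(m)$ by Theorem \ref{gcd}.
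\end{proof}

\begin{proof}[Proof of Theorem \ref{excess}]
Apply Lemma \ref{pullback} to $Z=D$. Subtract $\ell_v$, take positive parts, and sum over $n$. This gives
\[
P^j\ex_f\le d^{-j}\sum_n\ex_{f_n}+C_j\lambda_{Z'}+O(1),
\]
where $Z'$ has codimension at least two. By Theorem \ref{gcd}, Proposition \ref{onelevel} and \eqref{levels},
\[
\limsup_{m\to\infty}\frac{\av{\ex_f}_m}m\le C\Big(\frac{\deg D}e+je\rho^j\Big).
\]
Let $j\to\infty$ and then $e\to\infty$.
\end{proof}

\section{Inseparable fields of definition}\label{sec:insep}

\begin{proof}[Proof of Theorem \ref{main}]
The statement depends only on $\varphi$, $D$ and $Z_0$ over $\kk$. So we may assume that $g_r(\varphi)=1$, and that $D=\{f=0\}$ with $f$ absolutely irreducible and one coefficient of $f$ equal to $1$. We take $K$ to be generated over $F$ by the coefficients of $\varphi$ and $f$, and we replace $Z_0$ by the union of its conjugates over $K$.

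By the last paragraph of Section \ref{sec:global}, it suffices to prove that $\av{\ex_f}_m=o(m)$. The proof of Theorem \ref{gcd} did not use separability, so we only need Proposition \ref{onelevel}.

Let $\partial$ be a nonzero derivation of $K$, extended to $K^{\rm sep}$. If $\partial\theta\ne0$, then $K/F$ is separable and we are done. Suppose that $\partial\theta=0$. Jets are now tangent vectors to $Y$, that is, modules over the dual numbers with constant term $\theta$. Lemmas \ref{aux} and \ref{different}, and the bounds \eqref{deriv} and \eqref{derivg}, hold with the same proofs. There are two cases.

\emph{Case 1: $\partial\varphi\ne0$.} Since $g_r(\varphi)=1$, the vector $\partial\varphi$ is not tangent to the scaling orbit. Replace $\cJ$ by the open set of all such tangent vectors, which is stable under passing to neighbours and under $G$. Under $\Psi=d\Psi_0$ it corresponds to the pairs $(z_0,z_1)$ that are linearly independent.

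An analytic subset stable under $\SL_r(\bF_q[\theta^{\pm1}])$ is stable under $\SL_r(F_\infty)$, by continuity. By analyticity, it contains the image of any of its points under a neighbourhood of the identity in $\SL_r(\bC_\infty)$. For $r\ge3$, the orbit map of this group at an independent pair is a submersion. So Lemma \ref{dense} holds for the new $\cJ$. Propositions \ref{nc} and \ref{onelevel} then follow as before.

\emph{Case 2: $\partial\varphi=0$.} Then $\partial\chi=0$ for all $\chi\in\cO_m$. By the choice of $K$ and the normalization of $f$, the form $f^\partial$ is not a multiple of $f$. In other words, the zero jet is not tangent to $D$ at its generic point. Neighbours of zero jets are zero jets, so the same holds for every $D_i$.

Hence $\Sigma'=\{f_n=f_n^\partial=0\}$ has codimension at least two. Since $\partial(f_n(\chi))=f_n^\partial(\chi)$, the bound \eqref{deriv} gives
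\[
\ex_{f_n}\le C'\lambda_{\Sigma'}+\log\cN+O(1).
\]
Proposition \ref{onelevel} now follows from Theorem \ref{gcd} and Lemma \ref{different}.
\end{proof}

\end{document}
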